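\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{con}{Conjecture}
\newtheorem{lem}{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\low}{low}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The polynomial version of Makeev's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $2n\ge 4$ points of a circle can be mapped into any $C^1$-smooth simple closed plane curve by a non-constant complex polynomial of degree less than $n$. This was conjectured by Greene and Lobb; the case $n=2$ is Makeev's conjecture on inscribed quadrangles. The number of points cannot be increased, and corners cannot be allowed. We also disprove the conjectured description of all point sets with this property.
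\end{abstract}

\maketitle

\section{Introduction}

Makeev~\cite{mak1995} asked which quadrangles have a similar copy on every smooth closed curve. In complex notation, the answer he proposed reads as follows.

\begin{con}
\label{con-makeev}
Let $Q\subset\mathbb C$ consist of four points of a circle, and let $C\subset \mathbb C$ be a smooth simple closed curve. Then some polynomial of degree one maps $Q$ into $C$.
\end{con}

Karasev~\cite{kar2010} obtained a partial result from a conservation law: if three vertices of a quadrangle similar to $Q$ travel once around $C$, then the path of the fourth vertex encloses the same signed area as $C$. Area arguments (see also Tao~\cite{tao2017}) later settled the case of convex curves~\cite{aa2018,mat2021}. Greene and Lobb turned the question into one about Lagrangian tori and proved Conjecture~\ref{con-makeev}, first for rectangles~\cite{gl2021} and then in general~\cite{gl2023}.

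A polynomial of degree less than $n$ has $2n$ real parameters, so one may hope to place $2n$ points on a curve with it. In~\cite[Conjecture~1.1]{gl2024} Greene and Lobb proposed that Makeev's statement is the first in an infinite series.

\begin{con}
\label{con-gl}
Let $n\ge 2$, let $Q\subset\mathbb C$ consist of $2n$ points of a circle, and let $C\subset\mathbb C$ be a smooth simple closed curve. Then there is a non-constant complex polynomial $p$ of degree at most $n-1$ such that $p(Q)\subset C$.
\end{con}

They proved it for $n=3$, and for all $n$ when $Q$ is the union of the vertex sets of two regular $n$-gons. In the first proof a counterexample yields a Lagrangian embedding of $S^1\times(T^{n-1}\# T^{n-1})$, which is excluded by the theorem of Fukaya and Irie on aspherical Lagrangians; for $n\ge4$ this manifold is not aspherical. The second proof uses the Floer homology of two monotone tori with a symmetry, and for a general $Q$ there is neither monotonicity nor symmetry. Our main result is the full conjecture.

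\begin{thm}
\label{thm-main}
Conjecture~\ref{con-gl} is true for every $n\ge 2$. It suffices that $C$ be $C^1$-smooth.
\end{thm}

Here a $C^1$-smooth simple closed curve is the image of a $C^1$ embedding of the circle. The proof uses only two properties of the space of value vectors $(p(q))_{q\in Q}$, the first being the algebraic form of the conservation of area. Put $\one=(1,\dots,1)$, and call the complex multiples of $\one$ \emph{constant} vectors.

\begin{thm}
\label{thm-linear}
Let $n\ge 2$, and let $V\subset\mathbb C^{2n}$ be a complex linear subspace of dimension $n$ such that

a) for some nonzero real numbers $\lambda_1,\dots,\lambda_{2n}$ we have $\sum_j\lambda_j|v_j|^2=0$ for all $v\in V$;

b) $V\cap\mathbb R^{2n}=\mathbb R\one$.

Then for every $C^1$-smooth simple closed curve $C\subset\mathbb C$ there is a non-constant vector $v\in V$ with all its coordinates in $C$.
\end{thm}

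For example, if $Q$ is on the unit circle, the polynomials $p$ in Theorem~\ref{thm-main} may be replaced by the fractions $p/p_0$, where $p_0$ is any fixed polynomial of degree at most $n-1$ without zeros in the closed unit disc.

Theorem~\ref{thm-main} is sharp in two respects. For $n=2$ the second statement below is well known, see~\cite{mat2021}.

\begin{thm}
\label{thm-sharp}
Let $n\ge2$, and consider non-constant polynomials of degree at most $n-1$.

1) Fix an ellipse that is not a circle. For almost every set of $2n+1$ points of the unit circle, no such polynomial maps the set into the ellipse.

2) For almost every set of $2n$ points of the unit circle there is a triangle such that no such polynomial maps the set into the boundary of the triangle.
\end{thm}

Greene and Lobb also proposed a description of all the sets that behave like the concyclic ones~\cite[Conjecture~1.7]{gl2024}.

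\begin{defn}
A set $Q\subset\mathbb C$ of $2n$ points is \emph{universal} if it can be mapped into every smooth simple closed curve by a non-constant polynomial of degree at most $n-1$. It is \emph{cyclically reducible} if for some integers $a\ge2$, $b\ge1$ with $ab\le n-1$ a non-constant polynomial of degree at most $a$ maps $Q$ onto at most $2b+2$ points of a circle.
\end{defn}

\begin{con}
\label{con-class}
A set of $2n$ points is universal if and only if it lies on a circle or is cyclically reducible.
\end{con}

The ``if'' part follows from Theorem~\ref{thm-main} by composing polynomials. The ``only if'' part turns out to be false.

\begin{thm}
\label{thm-class}
Let $n\ge5$ be odd, and let $Q_\epsilon$ be obtained from the set of roots of $z^{2n}=1$ by replacing $\pm1$ with $\pm(1+\epsilon)$. For all small $\epsilon>0$ the set $Q_\epsilon$ is universal, does not lie on a circle, and is not cyclically reducible.
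\end{thm}

The case of six points, stated separately as~\cite[Conjecture~1.6]{gl2024}, is not decided here.

Finally, some of the points in Theorem~\ref{thm-main} may be allowed to merge.

\begin{thm}
\label{thm-inf}
Let a simple closed curve $C$ be the zero set of a $C^\infty$ function $h:\mathbb C\to\mathbb R$ with $dh\ne0$ on $C$. Let $q_1,\dots,q_k$ be distinct points of the unit circle $S^1$, and let $m_1,\dots,m_k$ be positive integers with sum $2n$, where $k\ge n\ge2$. Then there is a non-constant polynomial $p$ of degree at most $n-1$ such that $h\circ p|_{S^1}$ has a zero of order at least $m_j$ at $q_j$ for every $j$.
\end{thm}

For $n=2$ the multiplicities $(3,1)$ give the theorem on osculating circles~\cite[Theorem~2]{kar2010} for smooth curves that need not be convex, and $(2,1,1)$ is the case left open there. These two cases can be deduced from~\cite{gl2023} in the same way.

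Let us describe the proof of Theorem~\ref{thm-linear}. As in~\cite{gl2023,gl2024}, the solutions are the common points of two Lagrangian tori, and the constant solutions form a circle (Section~\ref{sec-tori}). If there are no others, a small perturbation leaves just two common points. We count the holomorphic strips going between them in either direction, recording their boundary classes, and get two series $f,g$ in variables $X_1,\dots,X_n,Y_1,\dots,Y_n$. No Floer homology is computed. Instead we use the failure of the Floer differential to square to zero, which here takes the form
$$
fg=X_1+\dots+X_n+Y_1+\dots+Y_n
$$
(Section~\ref{sec-count}). The strips of least area show that $f$ starts with $1+X_1\cdots X_n/(Y_1\cdots Y_n)$ (Section~\ref{sec-small}), and for $n\ge2$ this binomial does not divide a nonzero linear form.

The identity for the square of the differential goes back to Oh~\cite{oh1995}, and reading it as a factorization of the disc potential is familiar from mirror symmetry, see for example~\cite{chl2019}. Section~\ref{sec-small} is an explicit substitute for Po\'zniak's theorem on clean intersections~\cite{poz1999}. Separating two totally real subspaces by a quadratic form, as we do there, is a device from the study of polynomial convexity~\cite{wei1988}.

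\section{The two tori and the constant solutions}
\label{sec-tori}

Let $V$ be as in Theorem~\ref{thm-linear}. By (a), a vector of $V$ vanishes as soon as its coordinates with $\lambda_j>0$ vanish, and the same holds for $\lambda_j<0$. Hence there are exactly $n$ coordinates of each kind. Denote them by $z_1,\dots,z_n$ and $w_1,\dots,w_n$; each group is a coordinate system on $V$. Condition (a) gives a Hermitian norm
$$
|v|^2=\sum_{j=1}^n a_j|z_j|^2=\sum_{j=1}^n b_j|w_j|^2,\qquad a_j,b_j>0,
$$
which we scale so that $|\one|^2=\sum a_j=\sum b_j=1$. The corresponding symplectic form is
\begin{equation}
\label{eq-omega}
\omega=\frac i2\sum_j a_j\,dz_j\wedge d\bar z_j=\frac i2\sum_j b_j\,dw_j\wedge d\bar w_j .
\end{equation}
Let $V'$ be the orthogonal complement of $\one$ in $V$, and write
$$
v=c(v)\one+v',\qquad c(v)=\sum a_jz_j=\sum b_jw_j,\quad v'\in V'.
$$
The subspaces
$$
K'=\{v\in V' : \text{all } z_j\in\mathbb R\},\qquad L'=\{v\in V' : \text{all } w_j\in\mathbb R\}
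$$
are Lagrangian in $V'$, and $K'\cap L'=0$ by (b). Call a complex number $\zeta$ \emph{$\delta$-real} if $|\Im\zeta|\le\delta|\zeta|$.

\begin{lem}
\label{lem-form}
There are a complex quadratic form $P$ on $V'$ and $\delta>0$ with the following property. Let $v\in V$ be non-constant. If all the differences $z_j-z_k$ are $\delta$-real, then $\Im P(v')<0$. If all the differences $w_j-w_k$ are $\delta$-real, then $\Im P(v')>0$.
\end{lem}

\begin{proof}
We have $V'=K'\oplus iK'$. Being Lagrangian and transversal to $K'$, the subspace $L'$ has the form $\{Sy+iy : y\in K'\}$ with a symmetric operator $S$ on $K'$. Take an eigenbasis of $S$ as a complex basis of $V'$. In the resulting coordinates $\zeta_1,\dots,\zeta_{n-1}$,
$$
K'=\mathbb R^{n-1},\qquad L'=e^{i\beta_1}\mathbb R\times\dots\times e^{i\beta_{n-1}}\mathbb R,\qquad 0<\beta_k<\pi .
$$
Put $P=\sum e^{-i\beta_k}\zeta_k^2$. Then $\Im P<0$ on $K'\setminus\{0\}$ and $\Im P>0$ on $L'\setminus\{0\}$.

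The differences of the coordinates of $v$ depend only on $v'$, and $z_j(v')=\sum_k a_k(z_j-z_k)$. So if the differences $z_j-z_k$ are real, then $v'\in K'$; similarly for $w$ and $L'$. This proves the claim with $\delta=0$. By homogeneity and the compactness of the unit sphere of $V'$, it holds for some $\delta>0$.
\end{proof}

\begin{lem}
\label{lem-analytic}
It suffices to prove Theorem~\ref{thm-linear} for real analytic curves.
\end{lem}

\begin{proof}
Approximate a parameterization of $C$ in the $C^1$ norm by trigonometric polynomials. We get analytic simple closed curves $C^{(l)}$ and non-constant vectors $v^{(l)}\in V$ with coordinates in $C^{(l)}$. A subsequence converges to a vector $v\in V$ with coordinates in $C$. Suppose that $v=c\one$, and let $\tau$ be a unit tangent vector of $C$ at $c$. The differences of the coordinates of $v^{(l)}$ are chords of $C^{(l)}$ with both ends tending to $c$. Hence for large $l$ all the differences of the coordinates of $\bar\tau v^{(l)}$ are $\delta$-real. Then both inequalities of Lemma~\ref{lem-form} hold for this vector, which is impossible.
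\end{proof}

From now until the end of Section~\ref{sec-count} we assume that $C$ is analytic and that \emph{the conclusion of Theorem~\ref{thm-linear} fails for $C$}. Orient $C$ counter-clockwise and denote by $A$ the area it encloses.

Extending an analytic parameterization, we find a biholomorphic map $\Phi$ of a neighborhood $U$ of $C$ onto an annulus $\{|\Im\zeta|<\sigma\}$ in $\mathbb C/2\pi\mathbb Z$, taking $C$ to the positively oriented real circle. For small $\epsilon>0$ put
$$
C_\epsilon=\Phi^{-1}\{\zeta : \Im\zeta=\epsilon(\cos\Re\zeta+\kappa)\}.
$$
For $\kappa=1$ and $\kappa=-1$ this curve lies on opposite sides of $C$. Therefore we can choose $\kappa=\kappa(\epsilon)\in(-1,1)$ so that $C_\epsilon$ also encloses area $A$. Then $C_\epsilon$ meets $C$ transversally in exactly two points. The two lunes between the curves have the same area $\eta$. As $\epsilon\to0$ we have $\eta\to0$, and $C_\epsilon$ tends to $C_0=C$ in the $C^\infty$ topology.

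By~\eqref{eq-omega}, the tori
$$
K=\{v\in V: z_1,\dots,z_n\in C\},\qquad L_\epsilon=\{v\in V: w_1,\dots,w_n\in C_\epsilon\}
$$
are Lagrangian. Our assumption says that $K\cap L_0$ is the circle $\Delta=\{c\one : c\in C\}$.

Let $N$ be the closed $\rho$-neighborhood of $\Delta$ in $V$. For small $\rho$ we have $c(N)\subset U$, so the function
$$
F(v)=P\bigl(\Phi'(c(v))\,v'\bigr)
$$
is holomorphic near $N$. Multiplication by $\Phi'(c_0)$ makes the tangent line of $C$ at $c_0$ real, and the chords of $C$ and $C_\epsilon$ near $c_0$ are almost parallel to this line, uniformly in $c_0\in C$. So we can fix $\rho$ such that for all small $\epsilon$ Lemma~\ref{lem-form} applies to the vectors $\Phi'(c(v))v$ and gives
\begin{equation}
\label{eq-signs}
\Im F(v)<0\ \text{ on } K\cap N,\qquad \Im F(v)>0\ \text{ on } L_\epsilon\cap N,\qquad\text{whenever } v'\ne0 .
\end{equation}

For small $\epsilon$ the set $K\cap L_\epsilon$ lies in $N$ by compactness. By~\eqref{eq-signs} it consists of the two vectors $c\one$ with $c\in C\cap C_\epsilon$. At such a point the tangent spaces of the tori, multiplied by $\Phi'(c)$, are
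\begin{equation}
\label{eq-tangent}
\mathbb R\one\oplus K'\quad\text{and}\quad e^{i\psi}(\mathbb R\one\oplus L'),
\end{equation}
where $\psi$ is the slope angle of $\Phi(C_\epsilon)$ and $0<|\psi|\le\epsilon$. For $\epsilon\le\delta$ the function $\Im P$ is negative on $K'\setminus\{0\}$ and positive on $e^{i\psi}L'\setminus\{0\}$. Thus $K$ and $L_\epsilon$ intersect transversally in exactly two points.

\section{The strips of small area}
\label{sec-small}

Fix an open ball $B\subset V$ centered at the origin and containing $N$, $K$, and $L_\epsilon$ for all small $\epsilon$.

\begin{defn}
A smooth family $J=(J_t)_{t\in[0,1]}$ of $\omega$-compatible almost complex structures on $V$ is \emph{admissible} if $J_0=J_1=i$, and every $J_t$ equals $i$ on $N$ and outside $B$. A \emph{strip} is a smooth map $u:\mathbb R\times[0,1]\to V$ of finite \emph{area} $\int u^*\omega$ such that
$$
\partial_su+J_t(u)\partial_tu=0,\qquad u(s,0)\in K,\quad u(s,1)\in L_\epsilon,
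$$
and $u(s,\cdot)$ converges uniformly to points of $K\cap L_\epsilon$ as $s\to\pm\infty$. It goes \emph{from} the limit at $-\infty$ \emph{to} the limit at $+\infty$.
\end{defn}

Since the tori are transversal, the convergence at the ends is exponential, and the linearization of the equation at $u$ is a Fredholm operator~\cite{flo1988,oh1993}. Its index is the \emph{index} of $u$, and $u$ is \emph{regular} if this operator is surjective. By the maximum principle for $|u|^2$, all strips lie in the closure of $B$.

\begin{lem}
\label{lem-area}
There is $\hbar>0$ such that, for all small $\epsilon$ and all admissible $J$, every strip not contained in $N$ has area at least $\hbar$.
\end{lem}

\begin{proof}
The compact set $\Sigma=\{v : \dist(v,\Delta)=\rho/2\}$ is disjoint from $K\cap L_0$. So there is $\rho_1<\rho/2$ such that, for all small $\epsilon$, a closed ball of radius $\rho_1$ centered on $\Sigma$ meets at most one of the tori $K$, $L_\epsilon$. Such a ball lies in $N$ and misses $\Delta$.

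A strip has its ends on $\Delta$, so if it leaves $N$, it passes through the center of one of these balls. Its part in the ball is a compact non-constant holomorphic curve for the standard complex structure, with boundary on the sphere and on one torus. The monotonicity lemma for such curves~\cite[Propositions~4.3.1 and~4.7.2]{sik1994} bounds the area from below by a positive constant, depending only on $\rho_1$ and on the local geometry of the torus. The bound is uniform in $\epsilon$ because $L_\epsilon\to L_0$ in the $C^\infty$ topology.
\end{proof}

\begin{lem}
\label{lem-small}
For small $\epsilon$ there are, up to translation in $s$, exactly two non-constant strips contained in $N$. They lie in the line $\mathbb C\one$ and parameterize the two lunes between $C$ and $C_\epsilon$. Both go from the same point $x_-$ of $K\cap L_\epsilon$ to the other point $x_+$, and both are regular of index $1$.
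\end{lem}

\begin{proof}
Let $u=c\one+u'$ be a strip in $N$; it is holomorphic in $s+it$. The function $F\circ u$ is holomorphic and decays exponentially at both ends, since $u'$ does. By Cauchy's theorem,
\begin{equation}
\label{eq-cauchy}
\int_{\mathbb R}\Im F(u(s,0))\,ds=\int_{\mathbb R}\Im F(u(s,1))\,ds .
\end{equation}
By~\eqref{eq-signs} the left integrand is non-positive and the right one is non-negative, so both vanish identically. Using~\eqref{eq-signs} again, we see that $u'=0$ on the boundary of the strip, and hence everywhere.

Now lift $\Phi\circ c$ to a holomorphic map $\zeta:\mathbb R\times[0,1]\to\mathbb C$. It takes the lower side to the real axis, the upper side to the graph of $\epsilon(\cos x+\kappa)$, and the ends to crossing points of these two lines. The number of preimages of a point off the two lines is the winding number of the boundary loop around it. On the successive lunes between the two end points this number is alternately $+1$ and $-1$, in some order, and elsewhere it is zero. If $\zeta$ is not constant, these numbers are non-negative and not all zero. Hence the end points are neighbors, and $\zeta$ maps the open strip conformally onto the lune between them.

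Conversely, every lune has such a parameterization, unique up to translation. A lune above the axis is traversed from left to right, and a lune below it from right to left. In both cases the strip starts at a point where the graph crosses the axis upwards. Modulo $2\pi$ we get two strips with the same initial point and the same final point. They lie in $N$ if $\epsilon$ is small.

It remains to consider the linearized operator at one of these strips. It is the standard operator $\bar\partial$ on $V$-valued functions, with boundary values tangent to the tori. Multiply the functions by $\Phi'(c(s,t))$, which is holomorphic and has nonzero limits at the ends. The operator is unchanged, and the boundary conditions take the form~\eqref{eq-tangent} with a function $\psi=\psi(s)$, $|\psi|\le\epsilon$. So the problem splits according to $V=\mathbb C\one\oplus V'$.

The first summand is the linearized operator of an embedded lune on a surface, which is surjective of index $1$, see~\cite{srs2014}. The second summand has the boundary conditions $K'$ and $e^{i\psi(s)}L'$. An element $\xi$ of its kernel decays exponentially, and~\eqref{eq-cauchy} with $P\circ\xi$ in place of $F\circ u$ shows that $\xi=0$. When $\psi$ is deformed linearly to $0$, the boundary conditions stay transversal at the ends, so the operator stays Fredholm. For $\psi=0$ it is translation invariant and has index $0$. Thus the second summand is injective of index $0$, and so is invertible.
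\end{proof}

We now fix $\epsilon>0$ so small that all of the above holds and $\eta<\hbar$, and write $L=L_\epsilon$. Denote by $u_1$ the strip of Lemma~\ref{lem-small} whose lune is outside $C$, and by $u_2$ the one whose lune is inside. Both have area $\eta$.

\section{Counting the strips and the discs}
\label{sec-count}

Write the group $G=H_1(K;\mathbb Z)\oplus H_1(L;\mathbb Z)$ multiplicatively. It is free abelian with the basis $X_1,\dots,X_n,Y_1,\dots,Y_n$. Here $X_j$ is the loop in $K$ along which $z_j$ goes once counter-clockwise around $C$ while the other $z_k$ are fixed, and $Y_j$ is defined in the same way by $w_j$ and $C_\epsilon$. Integration of a primitive of $\omega$ gives a homomorphism
$$
\nu:G\to\mathbb R,\qquad \nu(X_j)=a_jA,\quad \nu(Y_j)=b_jA .
$$
Let $\Lambda$ be the ring of formal sums of elements of $G$ with coefficients in $\mathbb F_2$ that have, for every real $E$, only finitely many terms with $\nu\le E$.

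The oriented boundary $\partial u$ of a strip is a pair of paths, one in $K$ (with $s$ increasing) and one in $L$ (with $s$ decreasing). Define the class $[u]\in G$ as follows; the areas are given by Stokes' formula.
$$
\begin{array}{l|c|c}
\text{the strip } u & [u]\text{ is the class of} & \text{area of } u\\ \hline
\text{from } x_- \text{ to } x_+ & \partial u-\partial u_1 & \nu([u])+\eta\\
\text{from } x_+ \text{ to } x_- & \partial u+\partial u_1 & \nu([u])-\eta\\
\text{with equal ends} & \partial u & \nu([u])
\end{array}
$$
The class of a disc with boundary on $K$ or $L$ is the class of its boundary. The classes multiply when strips are concatenated or discs are attached to them. The cycle $\partial u_2-\partial u_1$ consists of the loop $C\one$ in $K$, run counter-clockwise, and the loop $C_\epsilon\one$ in $L$, run clockwise. Hence
\begin{equation}
\label{eq-m}
[u_1]=1,\qquad [u_2]=m:=\frac{X_1\cdots X_n}{Y_1\cdots Y_n},\qquad \nu(m)=0 .
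\end{equation}

The tori $K$ and $L$ are in general not monotone. What replaces monotonicity is the well-known description of the discs on a product torus, compare~\cite{chooh2006}. It applies because $J_0=J_1=i$.

\begin{lem}
\label{lem-discs}
Every non-constant holomorphic disc in $(V,i)$ with boundary on $K$ is regular and has Maslov index at least $2$. The discs of Maslov index $2$ have the classes $X_1,\dots,X_n$. For every $j$, the discs of class $X_j$ with one marked boundary point, taken up to reparameterization, form a manifold that is mapped diffeomorphically onto $K$ by evaluation at this point. The same is true for $L$ and $Y_1,\dots,Y_n$.
\end{lem}

\begin{proof}
Each coordinate $z_j$ of a disc is a holomorphic function with boundary values in $C$. So it is the composition of a finite Blaschke product, of some degree $d_j\ge0$, with the Riemann map onto the domain bounded by $C$. The Maslov index is $2\sum d_j$. The linearized problem is a direct sum of scalar Riemann--Hilbert problems of Maslov indices $2d_j\ge0$, and each of them is surjective. If the Maslov index is $2$, then one coordinate is a Riemann map and the others are constants in $C$. This gives the last claim.
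\end{proof}

We need the following standard facts on strips with boundary on two transversal compact Lagrangian submanifolds. They are the analytic ingredients of~\cite{flo1988,oh1993,oh1995}; see~\cite{fhs1995} for transversality and~\cite{fooo2009} for compactness and gluing in the general setting. None of them requires monotonicity.

\begin{enumerate}
\item
\emph{Transversality.} Let $O\subset V$ be open. After a generic perturbation of $J_t(v)$ for $(t,v)\in(0,1)\times O$, every non-constant strip that meets $O$ is regular. The regular strips of index $k$ form a manifold of dimension $k$. If the Lagrangians are orientable, a strip with equal ends has even index.

\item
\emph{Compactness.} A sequence of strips in a compact set, with fixed ends and index and with bounded area, has a subsequence converging to a chain of strips with trees of bubbles attached. The bubbles are spheres, $J_0$-holomorphic discs on $K$, and $J_1$-holomorphic discs on $L$. The total class and the total index are preserved in the limit, a disc contributing its Maslov index.

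\item
\emph{Gluing.} Suppose that all strips are regular, and consider the one-dimensional manifold of strips of index $2$ from $x$ to $x$, modulo translation. Every chain of two strips of index $1$, starting and finishing at $x$, is the limit of exactly one end of this manifold. The same holds for the constant strip at $x$ with a regular embedded disc of Maslov index $2$ attached at a marked boundary point, provided that $x$ is a regular value of the evaluation map on such discs.
\end{enumerate}

Apply (1) with $O=B\setminus N$. A strip that is not contained in $N$ meets $O$. A strip contained in $N$ is regular by Lemma~\ref{lem-small} if it is not constant, and by the transversality of the tori if it is constant. So we can fix an admissible $J$ for which all strips are regular. Because of the translations, every non-constant strip then has index at least $1$. Every disc bubble contributes at least $2$ to the index by Lemma~\ref{lem-discs}, and there are no sphere bubbles since $\omega$ is exact.

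It follows from (2) that the strips of index $1$ and of bounded area can neither break nor bubble, and so are finite in number up to translation. Hence we obtain two elements of $\Lambda$,
$$
f=\sum_{u \text{ from } x_- \text{ to } x_+}[u],\qquad g=\sum_{u \text{ from } x_+ \text{ to } x_-}[u],
$$
where the sums are over the strips of index $1$ modulo translation.

\begin{lem}
\label{lem-product}
In the ring $\Lambda$ we have $fg=X_1+\dots+X_n+Y_1+\dots+Y_n$.
\end{lem}

\begin{proof}
Fix $\alpha\in G$, and let $M_\alpha$ be the one-dimensional manifold of strips of index $2$ and class $\alpha$ from $x_-$ to $x_-$, modulo translation. All of them have area $\nu(\alpha)$, so (2) applies. By the lower bounds for the indices, a sequence leaving every compact subset of $M_\alpha$ has a subsequence converging to a configuration of one of two kinds.

The first kind is a chain of two strips of index $1$. Their indices are odd, so the middle point of the chain is $x_+$. The number of these chains modulo $2$ is the coefficient of $\alpha$ in $fg$.

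The second kind is the constant strip at $x_-$ with one disc of Maslov index $2$ and class $\alpha$ attached to one of its sides. By Lemma~\ref{lem-discs} there is exactly one such configuration if $\alpha$ is one of $X_1,\dots,X_n,Y_1,\dots,Y_n$, and there are none otherwise.

By (3) and Lemma~\ref{lem-discs}, each of these configurations is the limit of exactly one end of $M_\alpha$. Adding them makes $M_\alpha$ a compact one-dimensional manifold with boundary, and the number of its boundary points is even.
\end{proof}

\section{The proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
If the theorem is false, then by Lemma~\ref{lem-analytic} it fails for an analytic curve, and the results of Sections~\ref{sec-small} and~\ref{sec-count} apply. For a nonzero $\varphi\in\Lambda$ let $\low\varphi\in\mathbb F_2[G]$ be the sum of its terms with the least value of $\nu$. The ring of Laurent polynomials $\mathbb F_2[G]$ has no zero divisors, so $\low$ is multiplicative.

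The strips $u_1$ and $u_2$ contribute $1+m$ to $f$, by~\eqref{eq-m}. Any other strip $u$ counted in $f$ leaves $N$ by Lemma~\ref{lem-small}, so $\nu([u])\ge\hbar-\eta>0$ by Lemma~\ref{lem-area}. Thus $\low f=1+m$. Lemma~\ref{lem-product} shows that $g\ne0$ and
$$
(1+m)\low g=\low(X_1+\dots+X_n+Y_1+\dots+Y_n).
$$
The right hand side is the sum of a nonempty set of basis elements of $G$.

Pass to the group ring of $G/\langle m\rangle$. The left hand side becomes zero. But distinct basis elements of $G$ remain distinct in the quotient, since the ratio of two of them involves two variables, while a nontrivial power of $m$ involves all $2n\ge4$. So the right hand side does not become zero, a contradiction.
\end{proof}

Below we use two elementary facts. Let $p$ be a non-constant polynomial, and let $Z$ be a set of more than $2\deg p$ points of the unit circle.

\smallskip
$(*)$ \emph{The set $p(Z)$ is not contained in a line. If it is contained in a circle with center $\beta$, then $p=\alpha z^e+\beta$ for some $\alpha$ and $e$.}
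\smallskip

Indeed, we may take the line to be $\mathbb R$ and the circle to be the unit one. On the unit circle $\Im p$ and $|p|^2-1$ are trigonometric polynomials of degree at most $\deg p$, so if one of them vanishes on $Z$, it vanishes identically. In the first case $p$ is constant by the maximum principle. In the second case $p$ is a monomial, since otherwise its highest and lowest terms give a nonzero top harmonic in $|p|^2$.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We include the version with a denominator $p_0$; the theorem itself is the case $p_0=1$, for which conditions (a) and (b) were also established in~\cite[Section~2]{gl2024}. After a similarity, $Q$ consists of the points $q_j=e^{i\theta_j}$ with $0\le\theta_1<\dots<\theta_{2n}<2\pi$. Put
\begin{equation}
\label{eq-lambda}
\lambda_j=\prod_{k\ne j}\Bigl(\sin\frac{\theta_j-\theta_k}2\Bigr)^{-1}.
\end{equation}
Since $q_j-q_k=2ie^{i(\theta_j+\theta_k)/2}\sin\frac{\theta_j-\theta_k}{2}$, the number $q_j^{n-1}/\prod_{k\ne j}(q_j-q_k)$ equals $\lambda_j$ times a nonzero factor independent of $j$. If $T$ is a trigonometric polynomial of degree at most $n-1$, then $z^{n-1}T(z)$ agrees on the unit circle with a polynomial of degree at most $2n-2$. Its coefficient of $z^{2n-1}$ is zero, and by Lagrange's formula this means
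\begin{equation}
\label{eq-quadrature}
\sum_j\lambda_jT(q_j)=0 .
\end{equation}

Let $V$ be the space of the vectors $(p(q_j)/p_0(q_j))_j$ with $\deg p\le n-1$. It has dimension $n$ and contains $\one$. Taking $T=|p|^2$ in~\eqref{eq-quadrature} we get (a) with the weights $\lambda_j|p_0(q_j)|^2$. If $p/p_0$ is real on $Q$, then the trigonometric polynomial $\Im(p\bar p_0)$ of degree at most $n-1$ has $2n$ zeros, and so vanishes. Then $p/p_0$ is holomorphic in the closed unit disc and real on its boundary, hence constant. This is (b), and Theorem~\ref{thm-linear} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
1) Up to a similarity the ellipse is $|\zeta|^2+\kappa\Re\zeta^2=1$ with $0<\kappa<1$. If $p$ has degree $d\ge1$, then $|p|^2+\kappa\Re p^2-1$ is a trigonometric polynomial of degree exactly $2d$ on the unit circle. So only finitely many points of the circle are mapped into the ellipse. Consequently, the tuples $(p,q_1,\dots,q_{2n+1})$ with all $p(q_j)$ on the ellipse form a semialgebraic set of dimension at most $2n$. Its projection to $(S^1)^{2n+1}$ has measure zero.

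2) For a nonempty proper subset $I\subset\{1,\dots,2n\}$ put $\lambda(I)=\sum_{j\in I}\lambda_j$, with $\lambda_j$ from~\eqref{eq-lambda}. This is an analytic function on the connected domain $0<\theta_1<\dots<\theta_{2n}<2\pi$. It is not identically zero: there is $j$ such that exactly one of $j,j+1$ is in $I$, and $\lambda(I)$ is unbounded when $\theta_{j+1}\to\theta_j$. So for almost every $Q$ all the numbers $\lambda(I)$ are nonzero. Fix such a $Q$, and let $V$ be as in the previous proof, with $p_0=1$.

Write $v=x+iy$ with real vectors $x,y$, and denote by $\osc$ the difference between the largest and the smallest coordinate. By (b), the seminorm $\osc y$ on $V$ vanishes only on constants, so $\osc x\le M\osc y$ on $V$ for some $M$. Consider the triangle with vertices $-1$, $1$, $i\epsilon$, where $M\epsilon<1$. Suppose that a non-constant $v\in V$ has all its coordinates on the boundary of this triangle. Put $I=\{j : y_j>0\}$ and $h_j=1-|x_j|$, so that $y_j=\epsilon h_j$ for $j\in I$.

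If $I$ is empty or contains all the indices, then $\osc y\le\epsilon\osc x\le M\epsilon\osc y$, so $v$ is constant. Hence $I$ is a nonempty proper subset, and $H=\max h_j>0$. We have $\osc x\le M\epsilon H$, and therefore $|h_j-H|\le M\epsilon H$ for all $j$. By~\eqref{eq-quadrature} with $T=\Im p$ we have $\sum_{j\in I}\lambda_jh_j=0$. It follows that $|\lambda(I)|\le M\epsilon\sum_j|\lambda_j|$, which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-class}]
We first show that $Q_\epsilon$ is universal. The squares of its points form a set $Z_\epsilon$ of $n$ points, close to the vertices of a regular $n$-gon. Let $W\subset\mathbb C^n$ be the space of value vectors on $Z_\epsilon$ of polynomials of degree at most $(n-1)/2$. By $(*)$ we have $W\cap\mathbb R^n=\mathbb R\one$ for $\epsilon=0$, and this persists for small $\epsilon$.

Let $C$ be a smooth simple closed curve and $c\in C$. The affine space $\{v\in\mathbb C^n : v_1=c\}$ has real dimension $2n-2$. It contains the torus $\{c\}\times C\times\dots\times C$ and the affine subspace $\{v\in W : v_1=c\}$, both of real dimension $n-1$. They meet at $c\one$, and the intersection there is transversal because $W\cap\mathbb R^n=\mathbb R\one$. A closed manifold and an affine subspace have intersection number zero modulo $2$, so there is another common point. It gives a non-constant $p$ with $p(Z_\epsilon)\subset C$. The polynomial $p(z^2)$ has degree at most $n-1$ and maps $Q_\epsilon$ into $C$.

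The set $Q_\epsilon$ has $2n-2$ points on the unit circle and two points off it. By $(*)$, no non-constant polynomial of degree less than $n-1$ maps it into a circle. In particular $Q_\epsilon$ does not lie on a circle. Moreover, if it is cyclically reducible, then $a=n-1$ and $b=1$, and some polynomial $R_\epsilon$ of degree exactly $n-1$ maps it onto at most four points of a circle.

Suppose that this happens for a sequence $\epsilon\to0$. Normalize $R_\epsilon$ to have zero constant term and norm one, and pass to a limit $R$. This non-constant polynomial maps the regular $2n$-gon $Q_0$ onto at most four points, lying on a circle or a line. By $(*)$, $R=\alpha z^e$ with $1\le e<n$. The number of its values on $Q_0$ is $2n/\gcd(e,2n)$. This number is greater than $2$, and it is not $4$ because $n$ is odd. So it is $3$, which means that $e=2n/3$ is an even number, $n\ge9$, and $e\ge6$.

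Split $Q_0$ into three groups according to the value of $z^e$, and split $Q_\epsilon$ accordingly. For small $\epsilon$ the values of $R_\epsilon$ on different groups are different, so $R_\epsilon$ is constant on two of the groups. The two moved points belong to the same group. Hence one of these two groups is the full set of roots of an equation $z^e=\zeta$, and
$$
R_\epsilon=\beta+(z^e-\zeta)T(z),\qquad \deg T=n-1-e=\frac e2-1>0 .
$$
The other group contains at least $e-2$ points at which $z^e$ takes one and the same value, different from $\zeta$. So $T$ takes equal values at $e-2>\deg T$ points, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-inf}]
Take sets $Q_l\subset S^1$ of $2n$ points, containing $q_1,\dots,q_k$, in which $m_j$ points tend to $q_j$ as $l\to\infty$. Theorem~\ref{thm-main} gives non-constant polynomials $p_l$ of degree at most $n-1$ with $p_l(Q_l)\subset C$. They are bounded at $k\ge n$ fixed points, so their coefficients are bounded. Write
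$$
p_l=c_l+\epsilon_lr_l,\qquad c_l=p_l(q_1)\in C,\quad \epsilon_l>0,\quad \|r_l\|=1 .
$$
Passing to a subsequence, assume that $c_l\to c$, $\epsilon_l\to\epsilon$, and $r_l\to r$. The polynomial $r$ is nonzero and vanishes at $q_1$, so it is not constant.

If $\epsilon>0$, then $p=c+\epsilon r$ is as required, by Rolle's theorem. If $\epsilon=0$, then the functions $\epsilon_l^{-1}\,h\circ p_l$ converge on $S^1$, with all derivatives, to $dh_c\circ r$. This is a trigonometric polynomial of degree at most $n-1$, and by Rolle's theorem it has $2n$ zeros counted with multiplicity. So it vanishes identically, and $r$ maps the unit circle into a line, contrary to $(*)$.
\end{proof}

\end{document}
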